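# Adaptation of the log-concave maximum likelihood estimator in dimension four and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the maximum likelihood estimator of a log-concave density on $\mathbb R^d$ with $d\ge4$. Its worst-case squared Hellinger risk is $n^{-2/(d+1)}$, up to a logarithm, and it has been an open problem whether the estimator does better at smooth densities. We show that it does, in every dimension. At normal densities, and more generally at smooth, strongly log-concave densities, the risk is $O(n^{-4/(d+4)})$ for $4\le d\le8$ and $O(n^{-8/(3d)})$ for $d\ge9$. The first of these is the rate conjectured by Seregin and Wellner. For $d\ge5$ both bounds are of smaller order than the expected normalized log-likelihood ratio. They also hold locally, without smoothness or correct specification away from the region of interest. The proof controls the bias by moving the observations along flows which preserve their distribution.

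## 1. Introduction

A probability density on $\mathbb R^d$ is called log-concave if it equals $e^\phi$ for a concave function $\phi$. Such a density can be estimated by maximum likelihood without any tuning parameter. The estimator $\hat f_n$ was analyzed by Dümbgen and Rufibach (2009) for $d=1$ and by Cule, Samworth and Stewart (2010) for general $d$. Dümbgen, Samworth and Schuhmacher (2011) extended it to a functional on general distributions, and Barber and Samworth (2021) proved this functional to be locally Hölder continuous. A survey is given by Samworth (2018).

Our concern is the accuracy of $\hat f_n$, computed from independent observations $X_1,\dots,X_n$ with density $f_0$, in terms of
$$d_H^2(\hat f_n,f_0)=\int\bigl(\hat f_n^{1/2}-f_0^{1/2}\bigr)^2\,dx .$$
Seregin and Wellner (2010) conjectured that the optimal order of this loss is $n^{-4/(d+4)}$, as for densities with two bounded derivatives. Kim and Samworth (2016) showed that for $d\ge3$ the minimax risk is in fact larger, of order at least $n^{-2/(d+1)}$. The estimator $\hat f_n$ attains this bound up to a logarithm. This was proved by Kim and Samworth (2016) for $d=3$, and for $d\ge4$ by Kur, Dagan and Rakhlin (2019), who improved on Carpenter et al. (2018).

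The least favorable densities are nearly uniform on a ball, so one may hope that $\hat f_n$ adapts to more regular ones. For $d=3$, Feng et al. (2021) recovered the conjectured rate, up to logarithms, on classes which include the normal densities. They left adaptation in dimensions $d\ge4$ open. There, even for the standard normal density, we know of no published bound better than the worst-case one.

Let us explain the obstacle. The usual arguments start from
$$d_H^2(\hat f_n,f_0)\le \Lambda_n:=\frac1n\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f_0(X_i)} .$$
But $\hat f_n$ can fit individual observations, and at a normal density $\mathbb E\Lambda_n$ is at least of order $n^{-2/d}$; see Remark 2.3. This is the suboptimal rate of Birgé and Massart (1993) for classes with a divergent entropy integral. In convex regression with $d\ge5$ it is the true worst-case rate of least squares [Kur et al. (2024), Wang (2026)]. Any improvement on it has to show that the overfitting does little harm to the estimator itself.

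In Section 2 we state that $\hat f_n$ adapts to smooth densities in every dimension $d\ge4$, with a risk of order at most
$$n^{-4/(d+4)}+n^{-8/(3d)} .$$
Thus the conjectured rate holds, without logarithmic factors, for $4\le d\le8$. For $d\ge9$ our bound improves on both $n^{-2/(d+1)}$ and $n^{-2/d}$ by a power of $n$, but it does not reach $n^{-4/(d+4)}$.

Section 3 contains the underlying local result, whose proof treats variance and bias separately. The variance bound adapts a covering and concentration argument of Kur, Putterman and Rakhlin (2023). For the bias, the closest work is that of Cheng and Zhang (2026) on convex regression on a cube, with uniform design and Gaussian noise. They average translated fits, and their Theorem 3.4 leads to the same bias exponent as ours, together with a boundary term $n^{-5/(2d)}$. They show that this term is unavoidable, so that least squares is slower than $n^{-4/(d+4)}$ for $d\ge7$. Translations do not preserve our sampling distribution. We use compactly supported measure-preserving flows instead and condition on the observations which are not moved, so no boundary term arises. Comparing two opposite deformations is also a familiar device in proofs of the Mermin–Wagner theorem [see, e.g., Pfister (1981)].

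The proofs are collected in Section 4.

## 2. Global rates

Throughout, $d\ge4$ and $2<s\le4$ are fixed. We write $|\cdot|$ for the Euclidean and the operator norm, and $B(x,r)$ for an open ball.

### 2.1. The likelihood functional

Let $\Phi$ consist of the upper semicontinuous, concave functions $\phi:\mathbb R^d\to[-\infty,\infty)$ which tend to $-\infty$ at infinity. Let $\mathcal Q$ consist of the distributions which have a finite first moment and are not concentrated on a hyperplane. Put
$$L(\phi,Q):=\int\phi\,dQ-\int e^{\phi}\,dx+1 .$$
We use three known facts.

First, for $Q\in\mathcal Q$ the functional $L(\cdot,Q)$ has a unique maximizer in $\Phi$. Its exponential $f(\cdot|Q)$ is a probability density and is affinely equivariant [Dümbgen, Samworth and Schuhmacher (2011), Theorem 2.2 and Remark 2.4]. If $P_n$ denotes the empirical distribution of independent observations $X_1,\dots,X_n\sim P$, then $\hat f_n=e^{\hat\phi}=f(\cdot|P_n)$.

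Second, $\hat\phi$ is continuous on the convex hull $C_n$ of the observations and equals $-\infty$ elsewhere [Cule, Samworth and Stewart (2010)]. If $\Delta:C_n\to\mathbb R$ is continuous and $\hat\phi+\Delta$ is concave on $C_n$, then
$$\int\Delta\,dP_n\le\int_{C_n}\Delta\,\hat f_n\,dx. \tag{1}$$
This follows by differentiating $L(\hat\phi+\lambda\Delta,P_n)$ at $\lambda=0+$, as in Remark 2.3 of Dümbgen, Samworth and Schuhmacher (2011).

Third, let $D_1$ be the $L^1$-Wasserstein distance, and let $\lambda(P):=\min_{|v|=1}\mathbb E|v^\top(X_1-\mathbb EX_1)|$. For $P,Q\in\mathcal Q$, Barber and Samworth (2021) proved that
$$d_H\bigl(f(\cdot|P),f(\cdot|Q)\bigr)\le C_d\bigl(D_1(P,Q)/\lambda(P)\bigr)^{1/4}. \tag{2}$$

### 2.2. Smooth, strongly log-concave densities

For a matrix-valued function $A$ and $0<a\le1$, let $\|A\|_a$ be the sum of its supremum norm and its Hölder seminorm of order $a$. For $1<a\le2$ let $\|A\|_a:=\sup|A|+\|DA\|_{a-1}$. Given $K\ge1$, let $\mathcal F(s,K)$ be the family of densities $f_0=e^{\phi_0}$ on $\mathbb R^d$ such that $A:=-D^2\phi_0$ satisfies
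$$A\ge K^{-1}I\qquad\text{and}\qquad\|A\|_{s-2}\le K .$$
Our rates have the exponent
$$\alpha:=\min\Bigl\{\frac4{d+4},\ \frac{4s}{d(s+2)}\Bigr\},$$
which equals $4/(d+4)$ if and only if $d\le2s$. Note that $\alpha>2/(d+1)$, and that $\alpha>2/d$ when $d\ge5$.

**Theorem 2.1 (Global rate).** *There exists $C=C(d,s,K)$ such that for all $n\ge d+1$,*
$$\sup_{f_0\in\mathcal F(s,K)}\mathbb E\,d_H^2(\hat f_n,f_0)\le Cn^{-\alpha}.$$

**Example 2.2 (Normal densities).** By affine equivariance, Theorem 2.1 applies with $s=4$ to all nondegenerate normal distributions, with a constant depending only on $d$. The exponents compare as follows.

| $d$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|
| Worst case, $2/(d+1)$ | 2/5 | 1/3 | 2/7 | 1/4 | 2/9 | 1/5 | 2/11 |
| Theorem 2.1 | 1/2 | 4/9 | 2/5 | 4/11 | 1/3 | 8/27 | 4/15 |

The same exponents apply to the mixture $\frac12\mathcal N(\mu,I)+\frac12\mathcal N(-\mu,I)$ with $|\mu|<1$, for which $A(x)=I-\mu\mu^\top/\cosh^2(\mu^\top x)$.

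**Remark 2.3 (The likelihood ratio).** For $f_0\in\mathcal F(s,K)$ and large $n$ we have $\mathbb E\Lambda_n\ge cn^{-2/d}$. Here $c>0$ denotes various constants. To see this, place at least $cn$ disjoint balls of radius $n^{-1/d}$ within unit distance of the mode. Each of them contains no observation with probability at least $c$. On every empty ball, subtract from $\phi_0$ a smooth bump of height $cn^{-2/d}$ whose Hessian has norm at most $1/K$. The resulting function $\phi\in\Phi$ agrees with $\phi_0$ at all observations, and each bump removes mass at least $cn^{-1-2/d}$. The claim follows from $\Lambda_n\ge L(\phi,P_n)-L(\phi_0,P_n)$.

For $d\ge5$, therefore, Theorem 2.1 would be false for the loss $\Lambda_n$ used by Feng et al. (2021).

## 3. Local rates

We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-a})$ for every $a>0$.

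### 3.1. General distributions

On compact sets the rate $n^{-\alpha}$ requires only local regularity.

**Theorem 3.1 (Local rate).** *Let $P\in\mathcal Q$ satisfy $\int e^{a|x|}\,dP<\infty$ for some $a>0$, and let $f_0:=f(\cdot|P)$. Let $U$ be an open set on which $f_0$ is positive and is a density of $P$. Suppose that $A:=-D^2\log f_0$ is positive definite on $U$ and that $\|A\|_{s-2}$ is locally finite there. Then for each compact $S\subset U$ there is a constant $C$ such that w.o.p.*
$$\int_S(\hat f_n-f_0)^2\,dx\le Cn^{-\alpha}.$$

**Example 3.2.** If $P$ is log-concave, then it has an exponential moment and $f_0$ is its density. Thus Theorem 3.1 applies, with $s=4$, in the interior of the support of a Dirichlet distribution with all parameters greater than one. It applies likewise to a normal distribution truncated to any convex body.

### 3.2. A uniform bound on a ball

Both theorems are consequences of the next result. In it, $P$, $z$ and $\kappa$ may depend on $n$. The probability of the conclusion is uniform whenever that of the hypothesis is.

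**Proposition 3.3.** *Write $B_r:=B(z,r)$. Suppose that $P$ has a density $f_0=e^{\phi_0}$ on $B_8$, with $p:=f_0(z)\ge n^{-2/3}$. Let $2\le\kappa\le\exp((\log n)^{2/3})$, and assume that on $B_8$, with $A:=-D^2\phi_0$,*
$$\kappa^{-1}\le f_0/p\le\kappa,\qquad|\nabla\phi_0|\le\kappa,\qquad A\ge\kappa^{-1}I,\qquad\|A\|_{s-2}\le\kappa .$$
*Suppose further that for some fixed $c_0>0$, w.o.p.,*
$$\max_i|X_i|\le\log^2n\qquad\text{and}\qquad\sup_{B_8}|\hat\phi-\phi_0|\le n^{-c_0}. \tag{3}$$
*Then w.o.p., with $C=C(d,s,c_0)$,*
$$\int_{B_1}(\hat\phi-\phi_0)^2\,dx\le C\kappa^C(np)^{-\alpha}.$$

**Remark 3.4 (Origin of the exponent).** For $d\ge5$ and fixed $p$, the proof rests on three estimates for the error $\hat\phi-\phi_0$.

- Its averages over balls of radius $t$ are of order $n^{-2/d}t^{-2}$.
- Given the observations outside $B_3$, it lies within $L^2$-distance of order $n^{-2/(d+4)}$ of a fixed function.
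- Up to the same accuracy, displacements of length $t$ change that function by $O(n^{-1/d}t^{(s-2)/2})$.

Balancing the first and third estimates gives $\alpha$. The third comes from averaging two opposite deformations, which is accurate only to second order. This is why we gain nothing beyond $s=4$. Whether the rate $n^{-4/(d+4)}$ holds at smooth densities for $d\ge9$ remains open.

## 4. Proofs

From now on $n$ is large, $2\le\kappa\le\exp((\log n)^{2/3})$, and
$$q(x):=n^{-3}|x|^2 .$$
We write $a\lesssim b$ if $a\le C\kappa^Cb$, where $C$ depends only on $d$, $s$ and fixed exponents such as $c_0$. The factor $C\kappa^C$ is smaller than any fixed positive power of $n$. For nonsmooth functions, Hessian inequalities hold in the sense of distributions and gradient bounds hold almost everywhere.

We begin with two elementary lemmas on semiconcave functions.

**Lemma 4.1.** *Let $w:B(x,2r)\to[-\infty,\infty)$ be such that $w-\kappa|\cdot|^2/2$ is concave.*

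*(a) If $|w|\le r^2$ and $w$ is differentiable at $x$, then $|\nabla w(x)|\le3\kappa r$.*

*(b) If $r\le r_0(d)$ and $\int_{B(x,2r)}\min(w^2,1)\,dy\le r^{d+4}$, then $|w(x)|\le C_d\kappa r^2$.*

**Proof.** For (a), use $w(x+y)\le w(x)+\nabla w(x)^\top y+\kappa|y|^2/2$, with $y$ of length $r$ pointing against the gradient.

For (b), let $a=Cr^2\le1$. The set $\{|w|>a\}$ has measure at most $r^d/C^2$. Hence, for large $C=C(d)$, there is $y\in B(0,r)$ such that $|w|\le a$ at $x-y$, $x+y$ and $x+2y$. Midpoint concavity at $x$ and at $x+y$ yields
$$-a-\kappa r^2/2\le w(x)\le3a+\kappa r^2.\qquad\square$$

The second lemma shows that shrinking an error function locally almost preserves concavity.

**Lemma 4.2.** *Fix $\gamma>0$ and an integer $k\ge2+24/\gamma$. On some open set let $A=-D^2\phi_0$ satisfy $\kappa^{-1}I\le A\le\kappa I$. Let $\eta=\zeta^k$, where $\zeta$ is a $C^2$ function with values in $[0,1]$, $|\nabla\zeta|\lesssim\rho^{-1}$ and $|D^2\zeta|\lesssim\rho^{-2}$. Let $w$ be locally Lipschitz with*
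$$D^2w\le A+\sigma_0 1_{\{\eta=1\}}I$$
*for some $\sigma_0\in[0,1]$. Suppose that $|w|\lesssim\rho^2n^{-\gamma}$ and $|\nabla w|\lesssim\rho n^{-\gamma/2}$ on $\{0<\zeta<1\}$. Then $D^2(\eta w)\le3\kappa I$, and for $0\le\sigma\le1$,*
$$D^2(\phi_0+w-\sigma\eta w-q)\le\Bigl(\sigma_01_{\{\eta=1\}}-\frac{\sigma\eta}{2\kappa}\Bigr)I .$$

**Proof.** The function
$$E:=D^2(\eta w)-\eta D^2w=\nabla\eta\nabla w^\top+\nabla w\nabla\eta^\top+wD^2\eta$$
satisfies $|E|\lesssim\zeta^{k-2}n^{-\gamma/2}$ almost everywhere. Distinguishing the cases $\zeta\ge n^{-\gamma/8}$ and $\zeta<n^{-\gamma/8}$ gives
$$|E|\le\eta/(2\kappa)+n^{-3}.$$
The first claim follows. The second follows from $D^2(w-\sigma\eta w)=(1-\sigma\eta)D^2w-\sigma E$. $\square$

In the setting of Proposition 3.3 we put $m:=np\ge n^{1/3}$ and
$$\varepsilon^2:=\begin{cases}m^{-1/2}\log n,&d=4,\\ m^{-2/d},&d\ge5.\end{cases}$$
We shall use the following theorem of Bronshtein (1976). The concave functions on a unit ball which are bounded by $\Gamma$ and $\Gamma$-Lipschitz can be covered by $\exp(C_d(\Gamma/\delta)^{d/2})$ sets of diameter at most $\delta$ in the supremum norm.

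**Lemma 4.3.** *In the setting of Proposition 3.3, w.o.p.*
$$\Bigl|\int g\,d(P_n-P)\Bigr|\lesssim p\rho^d\varepsilon^2 \tag{4}$$
*simultaneously for all $\rho\in[\varepsilon^{1/2},8]$ and all $g:\mathbb R^d\to\mathbb R$ which satisfy $D^2g\le I$ and vanish outside a ball of radius $\rho$ contained in $B_8$.*

**Proof.** Each such ball is contained in one of polynomially many balls of comparable radius. So it suffices to consider one ball $B'$ of radius $\rho$, and functions $g$ vanishing outside $B'\cap B_8$.

Restricting $g$ to lines shows that $|\nabla g|\le2\rho$ and $|g|\le2\rho^2$. By Bronshtein's theorem, the class has $\rho^22^{-j}$-nets of logarithmic cardinality at most $C2^{jd/2}$.

Let $N:=\kappa m\operatorname{Leb}(B')$. Then $N\ge nP(B'\cap B_8)$ and $N\gtrsim m^{1/2}$. Chain along the nets up to the level $J$ with $2^J\le N^{2/d}<2^{J+1}$. A link at level $j$ is bounded by $C\rho^22^{-j}$. Apply Bernstein's inequality to it with exponent $C2^{jd/2}+\log^2n\le C'N$. W.o.p., $B'\cap B_8$ contains at most $2N$ observations, which bounds the remainder. Thus w.o.p.
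$$n\Bigl|\int g\,d(P_n-P)\Bigr|\le C\rho^2\Bigl(\sum_{j=0}^J2^{-j}\sqrt N\,(2^{jd/4}+\log n)+2^{-J}N\Bigr).$$
The right-hand side is at most $C\rho^2N^{1-2/d}$ if $d\ge5$, and at most $C\rho^2\sqrt N\log n$ if $d=4$. Both bounds give (4). $\square$

**Proof of Proposition 3.3.** Let $u:=\hat\phi-\phi_0$ on $B_8$, and define
$$t:=\varepsilon^{2/(s+2)}\ge\varepsilon^{1/2},\qquad\beta:=m^{-2/(d+4)}.$$
Then $\varepsilon^2=t^{s+2}$ and $\beta^2+t^{2s}\le2m^{-\alpha}$. So it suffices to prove that w.o.p.
$$\int_{B_1}u^2\,dx\lesssim\beta^2+t^{2s}. \tag{5}$$
Call a sample *good* if it satisfies (3) and (4). The sample is good w.o.p. For a good sample, $D^2u\le A$ on $B_8$ and $\int q\,dP_n\le n^{-2}$.

*Step 1: Uniform bounds and local averages.* Consider a good sample. Fix $\gamma>0$ so small that
$$3\gamma\le c_0,\qquad t\le n^{-\gamma},\qquad t^{s-2}\le n^{-3\gamma(d+4)}.$$
Suppose that for some $R\in[7,8]$ and $\rho\in[t,n^{-\gamma}]$,
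$$|u|\le\rho^2n^{-\gamma}\quad\text{on }B_R. \tag{6}$$
By (3) this is true for $R=8$ and $\rho=n^{-\gamma}$.

For $x\in B_{R-3\rho}$ choose $\eta$ as in Lemma 4.2, equal to one on $B(x,\rho)$ and supported in $B(x,2\rho)$. The required bound on $\nabla u$ comes from Lemma 4.1(a). Let $\psi$ be any smooth function supported in $B(x,\rho)$ with $|D^2\psi|\le1/(2\kappa)$. By Lemma 4.2 with $\sigma=1$ and $\sigma_0=0$, the function $\hat\phi-\eta u-\psi-q$ is concave. Hence (1) and (4) give
$$\int(\eta u+\psi)(e^u-1)\,dP\le\int(\eta u+\psi)\,d(P_n-P)+n^{-2}\lesssim p\rho^d\varepsilon^2. \tag{7}$$
Here we used that $p\rho^d\varepsilon^2\ge1/n$.

Taking $\psi=0$, we obtain
$$\int_{B(x,\rho)}u^2\,dy\lesssim\rho^d\varepsilon^2\le\rho^{d+4}t^{s-2}. \tag{8}$$
Thus Lemma 4.1(b) applies with $r=\rho n^{-2\gamma}$ and yields $|u(x)|\lesssim\rho^2n^{-4\gamma}$. So (6) remains true with $R-3\rho$ in place of $R$ and $\max(t,\rho n^{-\gamma})$ in place of $\rho$. After at most $1/\gamma$ repetitions we reach $\rho=t$, with $R>7$. In particular,
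$$|u|\le t^2\quad\text{and}\quad|\nabla u|\lesssim t\qquad\text{on }B_6. \tag{9}$$

Now fix a smooth, nonzero function $\chi\ge0$ supported in the unit ball, with $|D^2\chi|\le1/2$. Let $\chi_x(y):=\chi((y-x)/t)$. Apply (7) with $\rho=t$ and $\psi=\pm\kappa^{-1}t^2\chi_x$. Since $\eta u(e^u-1)\ge0$, this gives
$$\Bigl|\int\chi_x(e^u-1)\,dP\Bigr|\lesssim pt^{d+s}.$$
Using $|e^u-1-u|\le u^2$ and (8), we conclude that
$$\bar u(x):=\frac{\int\chi_xu\,dP}{\int\chi_x\,dP}\qquad\text{satisfies}\qquad|\bar u(x)|\lesssim t^s\quad\text{for }x\in B_1. \tag{10}$$

*Step 2: Conditional concentration.* Let $B:=B_3$ and $P_B:=P(\cdot\mid B)$, and let $\|\cdot\|_B$ be the norm of $L^2(P_B)$. Condition on the indices of the observations in $B$ and on the positions of all other observations. The $N$ observations in $B$ are then independent with distribution $P_B$. We write $\mathbb P'$ for the conditional probability.

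By Markov's inequality, w.o.p. the conditioning is such that $N\lesssim m$ and $\mathbb P'(\text{not good})\le n^{-2}$. Fix such a conditioning. We claim that there are a continuous function $b$ on $B$ and a number $\beta'\lesssim\beta$ with
$$\mathbb P'\bigl(\text{good and }\|u-b\|_B>\beta'\bigr)\le3e^{-m\beta^2}. \tag{11}$$

For a good sample, $B_8\subset C_n$, so no observation in $B$ is an extreme point of $C_n$. Hence all good samples have the same convex hull. Take two of them, with empirical distributions $P_n,P_n'$ and errors $u,u'$. Apply (1) to each, with $\Delta$ equal to plus or minus the difference of the two estimated log-densities. Adding the results and discarding a nonnegative integral over $C_n\setminus B$ gives
$$p\|u-u'\|_B^2\lesssim\int_B(u-u')(e^u-e^{u'})\,dP\le\int_B(u-u')\,d(P_n-P_n'). \tag{12}$$

By (9) and Bronshtein's theorem, we can partition the good samples into at most $e^H$ classes $\mathcal G_j$, where
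$$m\beta^2=\beta^{-d/2}\le H\lesssim m\beta^2,$$
such that $\sup_B|u-b_j|\le\beta$ on $\mathcal G_j$, for continuous functions $b_j$ with $|b_j|\le1$. By Bernstein's inequality, outside an event of $\mathbb P'$-probability at most $2e^{-H}$ we have, for all $j$ and $l$,
$$\Bigl|\sum_{i:X_i\in B}(b_j-b_l)(X_i)-N\int(b_j-b_l)\,dP_B\Bigr|\lesssim m\bigl(\beta\|b_j-b_l\|_B+\beta^2\bigr). \tag{13}$$
Remove the exceptional event from every class. Call $j$ *heavy* if $\mathbb P'(\mathcal G_j)\ge e^{-2H}$ after this removal. The other classes have total probability at most $e^{-H}$, so a heavy class exists.

Let $j$ and $l$ be heavy. Apply the bounded differences inequality [McDiarmid (1989)] to the Hamming distance from $\mathcal G_j$. It shows that some sample in $\mathcal G_j$ and some sample in $\mathcal G_l$ differ in at most $3\sqrt{NH}\lesssim m\beta$ observations.

For this pair, write $u-u'$ as $b_j-b_l$ plus a remainder bounded by $2\beta$ on $B$. The remainder contributes $\lesssim p\beta^2$ to the right-hand side of (12). Treating $b_j-b_l$ by (13), we find
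$$\|b_j-b_l\|_B^2\lesssim\beta\|b_j-b_l\|_B+\beta^2,$$
whence $\|b_j-b_l\|_B\lesssim\beta$. This proves (11), with $b=b_j$ for any heavy $j$.

Call a sample *typical* if it is good and $\|u-b\|_B\le\beta'$.

*Step 3: Moving the observations.* Fix a smooth function $h$ with compact support in $B$ and with $h=1$ on $B_2$. For $v\in\mathbb R^d$ with $|v|\le\kappa t$ define a vector field $\xi$, vanishing outside $B$, by
$$\xi_i(x):=\frac{p}{(d-1)f_0(x)}\sum_{j=1}^d\partial_j\Bigl(h(x)\bigl(v_i(x_j-z_j)-v_j(x_i-z_i)\bigr)\Bigr).$$
By antisymmetry, $\operatorname{div}(f_0\xi)=0$. Moreover, $\xi=pv/f_0$ on $B_2$, and $\|\xi\|_{C^2}\lesssim t$. Let $T=T_v$ be the flow of $\xi$ at time $1/2$. It is a $C^2$ diffeomorphism which preserves $P_B$ and is the identity outside $B$. We shall prove that
$$\|b\circ T_v^2-b\|_B^2\lesssim\beta^2+t^{2s}. \tag{14}$$

For a sample $X$ put
$$V(X):=L(\hat\phi,P_n)-\int_B\phi_0\,dP_n,$$
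and let $TX$ be the sample obtained by applying $T$ to each observation. Suppose that $X$, $TX$ and $T^{-1}X$ are typical. Let $\hat\phi_\pm$ and $u_\pm$ be the estimators and errors for $T^{\pm1}X$. Set
$$w_\pm:=u_\pm\circ T^{\pm1},\qquad w:=(w_++w_-)/2 .$$
Define $\phi_\pm:=\phi_0+w_\pm$ on $B$ and $\phi_\pm:=\hat\phi_\pm$ elsewhere. These functions need not be concave. But since $T$ preserves $P_B$, they satisfy
$$\int e^{\phi_\pm}dx=1,\qquad L(\phi_\pm,P_n)-\int_B\phi_0\,dP_n=V(T^{\pm1}X),$$
where $P_n$ belongs to $X$. Their average $\bar\phi$ therefore satisfies
$$L(\bar\phi,P_n)-\int_B\phi_0\,dP_n=\frac{V(TX)+V(T^{-1}X)}2+\frac12\int\bigl(e^{\phi_+/2}-e^{\phi_-/2}\bigr)^2dx. \tag{15}$$

Next we show that $\bar\phi$ is nearly concave. We have
$$|T^{\pm1}(x)-x\mp\xi(x)/2|+|DT^{\pm1}(x)-I\mp D\xi(x)/2|\lesssim t^2,\qquad|D^2T^{\pm1}|\lesssim t .$$
The chain rule, justified by mollification, and (9) give on $B_6$
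$$D^2w_\pm\le(DT^{\pm1})^\top(A\circ T^{\pm1})\,DT^{\pm1}+C\kappa^Ct^2\,1_BI .$$
When the two inequalities are averaged, the terms of first order cancel. Indeed,
$$|A\circ T+A\circ T^{-1}-2A|\lesssim t^{s-2},\qquad|D\xi|\,|A\circ T-A\circ T^{-1}|\lesssim t^{1+\min(s-2,1)}\le t^{s-2}.$$
Since also $t^2\le t^{s-2}$, we obtain
$$D^2w\le A+\sigma_01_BI\qquad\text{with }\sigma_0\lesssim t^{s-2}.$$

Choose $\eta$ as in Lemma 4.2 with $\rho=1$, equal to one on $B_4$ and supported in $B_5$. Let $\sigma:=2\kappa\sigma_0\le1$ and
$$\tilde\phi:=\bar\phi-\sigma\eta w-q .$$
By (9) and Lemma 4.2, $\tilde\phi$ is concave on $B_6$. Outside $B_5$ it coincides with the concave function $(\hat\phi_++\hat\phi_-)/2-q$. Hence $\tilde\phi\in\Phi$.

For $y\in\mathbb R$ and $a\in[0,1]$ one has $e^y-e^{y-ay}\ge ay$. Together with (4), this gives
$$L(\bar\phi,P_n)-L(\tilde\phi,P_n)\le\sigma\int\eta w\,d(P_n-P)+n^{-2}\lesssim pt^{s-2}\varepsilon^2=pt^{2s}. \tag{16}$$

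Now we combine (15) and (16) with $L(\tilde\phi,P_n)\le L(\hat\phi,P_n)$. The last integral in (15) is $\gtrsim p\|w_+-w_-\|_B^2$. Furthermore, by typicality and invariance of $P_B$,
$$\|b\circ T^2-b\|_B=\|b\circ T-b\circ T^{-1}\|_B\le\|w_+-w_-\|_B+2\beta'.$$
Consequently,
$$\frac{p\,\|b\circ T^2-b\|_B^2}{C\kappa^C}\le2V(X)-V(TX)-V(T^{-1}X)+C\kappa^Cp(\beta^2+t^{2s}). \tag{17}$$

It remains to remove the second difference of $V$. Under $\mathbb P'$ all samples $T^kX$ have the same distribution. Since
$$(n+2)\bigl(n^{-2}+3e^{-m\beta^2}\bigr)<1,$$
there exists a sample $X$ such that $T^kX$ is typical for $0\le k\le n+1$. For any two good samples $X,X'$, optimality of the estimator for $X$ gives
$$V(X')-V(X)\le\int_Bu'\,d(P_n'-P_n)\le2 .$$
Average (17) over the samples $T^kX$, $1\le k\le n$. The second differences telescope, and their average is at most $4/n\le4p\beta^2$. This proves (14).

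*Step 4: Conclusion.* Let $x\in B_1$ and $y=x+r\omega$, with $|\omega|=1$ and $0<r\le t$. Since $\xi=pv/f_0$ on $B_2$, we have $y=T_v^2(x)$ for
$$v=R\omega,\qquad R=p^{-1}\int_0^rf_0(x+r'\omega)\,dr'\le\kappa t .$$
Here $r\le\kappa R$ and $dr\le\kappa\,dR$, so $dy\le\kappa^d\,dv$. Hence (14) yields
$$\int_{B_1}\int_{B(x,t)}\bigl(b(y)-b(x)\bigr)^2dy\,dx\lesssim\int_{|v|\le\kappa t}\|b\circ T_v^2-b\|_B^2\,dv\lesssim t^d(\beta^2+t^{2s}).$$
For a typical sample the same bound holds with $u$ in place of $b$. By Jensen's inequality,
$$\int_{B_1}(u-\bar u)^2\,dx\lesssim\beta^2+t^{2s},$$
and (10) gives (5). Finally, by (11), the actual sample is typical w.o.p. $\square$

To verify condition (3) we need a crude global rate.

**Lemma 4.4.** *Let $P\in\mathcal Q$ with $\int e^{a|x|}dP\le\Gamma$ and $\lambda(P)\ge\lambda_0>0$. Then w.o.p., uniformly for fixed $a,\Gamma,\lambda_0$,*
$$\max_i|X_i|\le\log^2n\qquad\text{and}\qquad d_H^2\bigl(\hat f_n,f(\cdot|P)\bigr)\le n^{-1/(15d)}.$$

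**Proof.** The first claim follows from Markov's inequality. Let $M:=\log^2n$, and cover $B(0,M)$ by grid cubes $Q$ of side $\ell=n^{-1/(4d)}$. By Hoeffding's inequality, w.o.p. $|P_n(Q)-P(Q)|\le n^{-1/2}\log n$ for all of them. Testing against $1$-Lipschitz functions vanishing at the origin gives
$$D_1(P_n,P)\le2\sqrt d\,\ell+2M\sum_Q|P_n(Q)-P(Q)|+\int_{|x|\ge M}|x|\,dP\le n^{-1/(5d)}.$$
In particular, $\lambda(P_n)\ge\lambda(P)-2D_1(P_n,P)>0$, so $P_n\in\mathcal Q$. Now apply (2). $\square$

**Proof of Theorem 3.1.** By compactness and affine equivariance we may assume that $S$ is contained in a unit ball $B_1$ with $B_{10}\subset U$. Write $u=\hat\phi-\log f_0$. Note that
$$\min(y^2,1)\le8(e^{y/2}-1)^2\qquad\text{for }y\in[-\infty,\infty). \tag{18}$$
Thus Lemma 4.4 gives $\int_{B_9}\min(u^2,1)\,dx\le Cn^{-1/(15d)}$ w.o.p. By Lemma 4.1(b), condition (3) holds for some $c_0>0$. Proposition 3.3 applies with fixed $p$ and $\kappa$, and $|\hat f_n-f_0|\le C|u|$ on $B_1$. $\square$

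For the global result, the bound (3) has to be extended far into the tails.

**Lemma 4.5.** *There is $c_0=c_0(d)>0$ such that w.o.p., uniformly over $f_0\in\mathcal F(s,K)$,*
$$\sup_{\{f_0\ge n^{-2/3}\}}|\hat\phi-\phi_0|\le n^{-c_0},\qquad\int_{\{f_0\le n^{-1/2}/e\}}\bigl(\hat f_n^{1/2}-f_0^{1/2}\bigr)^2dx\le n^{-1/2}.$$

**Proof.** We may place the mode at the origin. Then, with constants depending on $d$ and $K$,
$$|\phi_0(0)|\le C,\qquad\phi_0(x)\le\phi_0(0)-\frac{|x|^2}{2K},\qquad|\nabla\phi_0(x)|\le K|x|. \tag{19}$$
So $f_0$ varies by a factor of at most $\exp(C\sqrt{\log n})$ on balls of bounded radius which meet $\{f_0\ge1/n\}$. Lemma 4.4 applies uniformly, because $f_0$ is uniformly bounded and has uniformly Gaussian tails.

Let $u:=\hat\phi-\phi_0$ and
$$c:=\frac1{30d},\qquad c_0:=\frac c{5(d+4)},\qquad S_0:=\mathbb R^d,\qquad S_j:=\{f_0\le n^{-jc}/e\}\quad(j\ge1).$$
We prove by induction on $j=0,1,\dots,20d$ that w.o.p.
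$$\int_{S_j}(e^{u/2}-1)^2\,dP\le n^{-(j+2)c}, \tag{20}$$
$$|u|\le n^{-c_0}\quad\text{on }\{f_0\ge n^{-(j+3/2)c}\}. \tag{21}$$
The lemma follows from (20) with $j=15d$ and (21) with $j=20d$.

For $j=0$, (20) is Lemma 4.4. Suppose that (20) holds for some $j$, and that (21) holds for $j-1$ if $j\ge1$. Let $x$ belong to the set in (21), but not to the corresponding set for $j-1$. Then $B(x,1)\subset S_j$, and $f_0\ge n^{-(j+7/4)c}$ on this ball. By (18),
$$\int_{B(x,1)}\min(u^2,1)\,dy\le8n^{-c/4}.$$
Lemma 4.1(b) with $r=n^{-c_0}$ now yields (21) for $j$. In particular, (21) for $j=0$, (19) and concavity imply that $\max\hat\phi\le C$.

It remains to deduce (20) for $j\ge1$ from (21) for $j-1$. Put $p:=n^{-jc}$ and $\zeta:=Z(\log(p/f_0))$. Here $Z$ is smooth and nondecreasing, with $Z=0$ on $(-\infty,0]$ and $Z=1$ on $[1,\infty)$. By the induction hypothesis, $|u|\le n^{-c_0}$ on a unit neighborhood of $\{0<\zeta<1\}$.

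Apply Lemmas 4.1(a) and 4.2 in the interior of $C_n$, with $\kappa=\log n$, $\gamma=c_0$, $\rho=\sigma=1$ and $\sigma_0=0$. They show that $\hat\phi-\eta u-q$ is concave on $C_n$, where $\eta=\zeta^k$. Let $\theta:=\max(u,-1)$, and interpret $ue^u$ as zero outside $C_n$. Since $u\le\theta$, (1) gives
$$\int\eta\,(ue^u-\theta)\,dP\le\int\eta\theta\,d(P_n-P)+n^{-2}. \tag{22}$$
Checking the cases $u\ge-1$ and $u<-1$ shows that
$$ue^u-\theta\ge\tfrac12(e^{u/2}-1)^2 .$$

To bound the right-hand side of (22), let $M:=\log^2n$ and $D:=\{\phi_0\ge-M\}\subset B(0,M)$. W.o.p. $D$ contains $C_n$, and then its complement contributes at most $P(D^c)\le n^{-2}$. On $D$,
$$\theta=\int_{-M-1}^M\bigl(1\{\max(\hat\phi,\phi_0-1)>y\}-1\{\phi_0>y\}\bigr)\,dy .$$
By inclusion and exclusion, the integrand is a signed sum of four indicators of convex sets. Moreover, $\eta$ vanishes outside $W:=\{f_0\le p\}$, and $1-\eta$ is a mixture of indicators of convex sets. Therefore
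$$\int_D\eta\theta\,d(P_n-P)\le8(2M+1)\sup_G|(P_n-P)(G\cap W)|,$$
where $G$ runs through the convex subsets of $D$.

Cover $B(0,M)$ by grid cubes $Q$ of side $\ell=n^{-1/(8d)}$. We have $P(Q\cap W)\le p\ell^d$ and $np\ell^d\ge n^{1/5}$. By Bernstein's inequality, w.o.p.
$$|(P_n-P)(Q\cap W)|\le p\ell^dn^{-1/20}\qquad\text{for all }Q.$$
At most $C(M/\ell)^{d-1}$ cubes meet the boundary of $G$. So the supremum is at most
$$CpM^d\bigl(n^{-1/20}+\ell\bigr)\le pn^{-3c}.$$
Inserting this into (22), and noting that $\eta=1$ on $S_j$, proves (20). $\square$

**Proof of Theorem 2.1.** Again let the mode be at the origin. Cover $\{f_0>n^{-1/2}/e\}$ by those balls $B(z,1)$, $z\in d^{-1}\mathbb Z^d$, which meet this set. By (19), their centers satisfy $|z|\le C\sqrt{\log n}$, and $f_0\ge n^{-2/3}$ on each ball $B(z,8)$.

In view of Lemmas 4.4 and 4.5, Proposition 3.3 applies to all these balls, with
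$$p=f_0(z),\qquad\kappa=Ce^{8K|z|}.$$
Their number is polylogarithmic in $n$. Adding the local bounds and the tail bound of Lemma 4.5, we obtain w.o.p.
$$d_H^2(\hat f_n,f_0)\le n^{-1/2}+Cn^{-\alpha}\sum_{z\in d^{-1}\mathbb Z^d}e^{C|z|}f_0(z)^{1-\alpha}.$$
Since $\alpha\le1/2$, it follows from (19) that the sum is bounded uniformly over $\mathcal F(s,K)$. Hence $d_H^2(\hat f_n,f_0)\le Cn^{-\alpha}$ w.o.p. The bound $d_H^2\le2$ takes care of the exceptional event and of small $n$. $\square$
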